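\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,chngcntr}
\usepackage[colorlinks]{hyperref}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newcommand{\newpar}{\subsection{\texorpdfstring{}{}}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}

\newcommand{\Db}{D^b}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ah}{\hat{A}}
\newcommand{\Bh}{\hat{B}}
\newcommand{\dbar}{\bar{\partial}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
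\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Derived categories and holomorphic one-forms without zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a smooth complex projective variety carries a holomorphic one-form
without zeros, then so does every smooth projective variety whose derived category embeds
into its own. In particular, this property is a derived invariant. The proof uses
the Fourier--Mukai transform on abelian varieties and matrix factorizations.
\end{abstract}

\maketitle

\section*{Introduction}

\newpar

This paper is about whether the derived category of a variety detects the zeros of its
holomorphic one-forms. All varieties are connected and defined over $\mathbb{C}$. For a
smooth projective variety $X$, let $\Db(X)$ be the bounded derived category of coherent
sheaves, and let $Z(\omega)$ be the zero locus of $\omega \in H^0(X, \Omega_X^1)$. We
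write $w(X)$ for the largest dimension of a subspace of $H^0(X, \Omega_X^1)$ in which
every nonzero element has empty zero locus.

The number of one-forms is a derived invariant \cite{PS11}, and so are several finer
cohomological invariants of the Albanese morphism \cite{Lom, CLP}. The number $w(X)$ is
more delicate. Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CKSW} have recently found
varieties with $w(X) = 0$ whose Albanese morphism is a homotopy fiber bundle over an
abelian variety of positive dimension. Zeros of one-forms can therefore be invisible in
cohomology, and one may ask if they are still visible in $\Db(X)$.

\begin{question} \label{question}
Is $w(X)$ a derived invariant? More generally, does the existence of a fully faithful
functor $\Db(X) \to \Db(Y)$ imply that $w(X) \geq w(Y)$?
\end{question}

We do not know of a place where this has been stated as a conjecture. The second part is
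suggested by Orlov's blow-up formula. If $Y$ is the blow-up of $M$ along a smooth
subvariety $X$ of codimension at least two, then $\Db(M)$ and $\Db(X)$ both embed into
$\Db(Y)$, and a local computation shows that a one-form without zeros on $Y$ induces
one-forms without zeros on $M$ and on $X$.

The closest earlier results concern equivalences. Lieblich and Olsson
\cite{LO} consider an equivalence that respects $\Pic^0$, and show that it is relative
over a dense open subset of the Albanese variety. Caucci and Lombardi \cite{CL} obtain
equivalences between the general fibers of certain irregular fibrations. These
statements do not decide the question, because the zeros of a one-form may all lie in
special fibers.

\newpar

One-forms are pulled back from abelian varieties, so we formulate the result in terms of
an arbitrary morphism to an abelian variety. Functors are understood to be exact and
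$\mathbb{C}$-linear.

\begin{theorem} \label{thm:main}
Let $X$ and $Y$ be smooth projective varieties, and let $\Phi \colon \Db(X) \to \Db(Y)$
be fully faithful. For every morphism $g \colon Y \to A$ to an abelian variety, there is
a morphism $f \colon X \to A$ such that
\[
	Z(g^* \omega) = \emptyset \quad \Longrightarrow \quad Z(f^* \omega) = \emptyset
\]
for every $\omega \in H^0(A, \Omega_A^1)$. If $\Phi$ is an equivalence and $g^*$ is
injective on one-forms, then one can arrange that $f^*$ is injective on one-forms as well.
\end{theorem}

There is no assumption on the dimensions of $X$ and $Y$, and no compatibility between
$\Phi$ and $g$ is required.

\newpar

The theorem answers both parts of Question~\ref{question} affirmatively.

\begin{corollary} \label{cor:embedding}
Suppose that there is a fully faithful functor $\Db(X) \to \Db(Y)$.
\begin{enumerate}
\item One has $w(X) \geq w(Y)$.
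\item If $Y$ has a smooth morphism onto an abelian variety $A$, then so does $X$.
\item The Kodaira dimension of $X$ satisfies $\kappa(X) \leq \dim X - w(Y)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), let $g$ be the Albanese morphism of $Y$. A form without zeros is nonzero, so
$f^*$ is injective on any subspace that computes $w(Y)$. For (2), note that a morphism
to $A$ is smooth exactly when no nonzero form on $A$ pulls back to a form with a zero.
Finally, (3) follows from (1) and the inequality $\kappa(X) \leq \dim X - w(X)$ of Popa
and Schnell \cite{PS14}.
\end{proof}

Thus a single one-form without zeros on $Y$ prevents the derived category of any variety
of general type, of any dimension, from embedding into $\Db(Y)$.

For equivalences, we can say more. Let $\cZ(X) \subseteq H^0(X, \Omega_X^1)$ be the set
of one-forms that have a zero. It is Zariski closed because $X$ is proper.

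\begin{corollary} \label{cor:equivalence}
If $\Db(X) \simeq \Db(Y)$, then there is a linear isomorphism between $H^0(X,
\Omega_X^1)$ and $H^0(Y, \Omega_Y^1)$ that identifies $\cZ(X)$ with $\cZ(Y)$. In
particular, $w(X) = w(Y)$, and the Albanese morphism of $X$ is smooth if and only if that
of $Y$ is.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the two Albanese morphisms. We obtain injective linear
maps $u \colon H^0(Y, \Omega_Y^1) \to H^0(X, \Omega_X^1)$ and $v \colon H^0(X,
\Omega_X^1) \to H^0(Y, \Omega_Y^1)$, which must then be isomorphisms, such that
\[
	v^{-1} u^{-1} \cZ(X) \subseteq v^{-1} \cZ(Y) \subseteq \cZ(X).
\]
By the descending chain condition, a linear automorphism that maps a closed set into
itself maps it onto itself. Both inclusions are therefore equalities, and so $u^{-1}
\cZ(X) = \cZ(Y)$.
\end{proof}

\newpar

The theorem has a birational counterpart. Let $X$ and $Y$ be birational smooth projective
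varieties, with a common resolution $p \colon W \to X$ and $q \colon W \to Y$. We write
$K_X \leq K_Y$ if the divisor $K_{W/X} - K_{W/Y}$ is effective. Kawamata's DK hypothesis
\cite{Kaw} predicts that $\Db(X)$ then embeds into $\Db(Y)$, and by
Corollary~\ref{cor:embedding} this would give $w(X) \geq w(Y)$. We do not prove the
hypothesis, but this consequence of it holds unconditionally. Recall that $X$, $Y$ and
$W$ have the same one-forms.

\begin{theorem} \label{thm:K}
If $K_X \leq K_Y$, then a one-form without zeros on $Y$ has no zeros on $X$. In
particular, $\cZ(X) = \cZ(Y)$ when $X$ and $Y$ are $K$-equivalent.
\end{theorem}

The proof, in \S\ref{par:K}, is independent of the rest of the paper.

\section*{Proof of the theorems}

\newpar

By Orlov's theorem \cite{Orl}, the fully faithful functor $\Phi$ is the integral transform
with some kernel $\sE \in \Db(X \times Y)$. It has both adjoints, so its essential image
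$\cA$ is an admissible subcategory of $\Db(Y)$. All functors below are derived, and we
omit pullbacks along projections when no confusion can result. The restriction of $\sE$
to $\{x\} \times Y$ is $\Phi(\sO_x)$, where $\sO_x$ is the skyscraper sheaf at $x \in X$.
Full faithfulness gives an isomorphism of graded algebras
\begin{equation} \label{eq:Ext}
	\Ext_Y^{\bullet} \bigl( \Phi(\sO_x), \Phi(\sO_x) \bigr)
		\simeq \Ext_X^{\bullet}(\sO_x, \sO_x) \simeq {\textstyle\bigwedge^{\bullet}} T_x X.
\end{equation}
In degree one, the isomorphism from $T_x X$ is the Kodaira--Spencer map of the family
$\sE$; compare \cite[Lemma~4.4]{Bri}.

\newpar

To see what is involved, consider the case where $X$ is a point and $\Phi(\sO_x)$ is an
exceptional sheaf $F$. Here the theorem says that every one-form on $Y$ has a zero. Being
rigid, $F$ is invariant under tensoring by $\Pic^0(Y)$, and so it lives on a fiber of the
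Albanese morphism. A one-form without zeros would place $F$ on a smooth locally closed
hypersurface with trivial normal bundle. That forces $\chi(F, F) = 0$, whereas $\chi(F,
F) = 1$.

Two difficulties appear when $\dim X > 0$. First, the Euler characteristic of
\eqref{eq:Ext} is zero anyway. We use the multiplication in \eqref{eq:Ext} instead.
Second, tensoring by $\Pic^0(Y)$ can move the objects $\Phi(\sO_x)$, as it does for
Mukai's equivalence. In that case an abelian variety acts on $X$, and the action itself
supplies one-forms without zeros.

\newpar

We begin with the first difficulty, which is local on the abelian variety. The proof uses
two standard devices from the theory of matrix factorizations: the higher homotopies of
Shamash and Eisenbud \cite[\S7]{Eis}, and the fact that partial derivatives of the
potential are null-homotopic.

\begin{proposition} \label{prop:local}
Let $x \in X$ and $S = \Supp \Phi(\sO_x)$. Let $a$ be a regular function on a
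neighborhood $X'$ of $x$, and $b$ a regular function on a neighborhood $Y'$ of $S$.
Suppose that multiplication by $b - a$ is the zero endomorphism of $\sE$ in $\Db(X'
\times Y')$. If $da$ vanishes at $x$, then $db$ vanishes at some point of $S$.
\end{proposition}

\begin{proof}
Subtracting a constant from both functions, we may assume that $a(x) = 0$. Suppose, for a
contradiction, that $db$ has no zeros on an open set $N$ with $S \subseteq N \subseteq
Y'$. We regard $N$ as a complex manifold.

Represent $\sE$ by a bounded complex $E$ of vector bundles, and let $F$ be its
restriction to $\{x\} \times N$. Consider the bounded graded algebra $R$ of smooth forms
\[
	R^k = \bigoplus_{i+j=k} A^{0,i} \bigl( N, \mathcal{H}om^j(F, F) \bigr).
\]
It acts, with the usual sign rule, on $A^{0,\bullet}(N, F)$. Let $D_0 = \dbar + d_F$ be
the differential of the latter complex. Brackets will denote graded commutators, so that
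$[D_0, -]$ is a differential on $R$. Since $\Phi(\sO_x)$ is supported in $N$, the
theorems of Dolbeault and GAGA identify the cohomology algebra $H^{\bullet}(R)$ with
\eqref{eq:Ext}. In particular, $H^k(R) = 0$ for $k < 0$, one has $H^0(R) =
\mathbb{C}$, and $H^{\bullet}(R)$ is generated by $H^1(R)$.

\smallskip
\emph{Step 1: the first homotopy.} By assumption, $b - a$ is the coboundary of an element
of degree $-1$ in the Dolbeault complex of $\mathcal{H}om^{\bullet}(E, E)$ on $X' \times
N$. Let $\Delta \subseteq X'$ be a coordinate ball centered at $x$. Identify each
$E^j|_{\Delta \times N}$, as a smooth bundle, with the pullback of $F^j$, extending the
identity over $x$. Restriction to the slices $\{t\} \times N$ gives operators $D_0(t) \in
D_0 + R^1$ and $s_1(t) \in R^{-1}$, depending smoothly on $t \in \Delta$, with
\[
	D_0(x) = D_0, \qquad D_0(t)^2 = 0, \qquad [D_0(t), s_1(t)] = b - a(t).
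\]
Put $s_1 = s_1(x)$, so that $[D_0, s_1] = b$. For a holomorphic tangent vector $v \in T_x
X$, let $\kappa_v \in R^1$ and $\tau_v \in R^{-1}$ be the derivatives of $D_0(t)$ and
$s_1(t)$ along $v$. Then $\kappa_v$ is a cocycle that represents, up to sign, the
Kodaira--Spencer class of $v$. The classes of the $\kappa_v$ therefore span $H^1(R)$.
Differentiating the last identity above, we find that
\begin{equation} \label{eq:derivative}
	[s_1, \kappa_v] + [D_0, \tau_v] = - da(v) = 0.
\end{equation}

\smallskip
\emph{Step 2: higher homotopies.} We claim that there are elements $s_j \in R^{1-2j}$,
for $j \geq 2$, such that
\[
	D = D_0 + s_1 + s_2 + \dotsb
\]
satisfies $D^2 = b$. Suppose that $s_1, \dotsc, s_{j-1}$ have been chosen in such a way
that $D' = D_0 + s_1 + \dotsb + s_{j-1}$ satisfies
\[
	(D')^2 = b + c + (\text{terms of degree} < 2 - 2j), \qquad c \in R^{2-2j}.
\]
For $j = 2$, this holds by Step~1. The operator $D'$ commutes with its own square and
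with the holomorphic function $b$, and so $[D_0, c] = 0$. Since $H^{2-2j}(R) = 0$, we can
write $c = -[D_0, s_j]$, which continues the induction. The process stops because $R$ is
bounded.

It follows that $\delta = [D, -]$ is an odd derivation of $R$ with $\delta^2 = [b, -] =
0$. It is the sum of $[D_0, -]$ and of terms that lower the degree. We shall show that
$1$ both is and is not in the image of $\delta$.

\smallskip
\emph{Step 3: $1$ is in the image of $\delta$.} Since $db$ has no zeros, we can cover $N$
by charts $N_i$ in which $b$ is one of the coordinates and the bundles $F^j$ are
holomorphically trivialized. On $N_i$, the operator $\partial_b$ commutes with $\dbar$,
and so $\eta_i = [\partial_b, D]$ is an odd matrix of $(0, \bullet)$-forms. Commuting
$\partial_b$ with $D^2 = b$ gives $[D, \eta_i] = 1$. Choose a partition of unity
$\rho_i$, and put $\eta = \sum \rho_i \eta_i \in R$. Then
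\[
	\delta \eta = 1 + \nu, \qquad \text{where} \quad \nu = \sum \dbar \rho_i \cdot \eta_i.
\]
Every term of $\nu$ has positive form degree, so $\nu$ is nilpotent. Thus $1 + \nu$ is
even, invertible and $\delta$-closed. The same is true of its inverse, and we obtain $1 =
\delta \bigl( (1 + \nu)^{-1} \eta \bigr)$.

\smallskip
\emph{Step 4: $1$ is not in the image of $\delta$.} By \eqref{eq:derivative}, the element
$\delta(\kappa_v + \tau_v)$ has components only in negative degrees. As it is
$\delta$-closed, its top component is a cocycle for $[D_0, -]$, and hence a coboundary.
We can therefore remove that component by adding an element of negative degree to
$\kappa_v + \tau_v$. After finitely many steps, we arrive at an odd $\delta$-closed
element of the form $\kappa_v + (\text{terms of lower degree})$. Now take linear
combinations of products of these elements. Since $H^{\bullet}(R)$ is generated by
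$H^1(R)$, every class in $H^k(R)$ has a representative $z_k$ that extends to a
$\delta$-closed element
\[
	z = z_k + z_{k-2} + \dotsb .
\]

Suppose that $1 = \delta y$. We may take $y = y_k + y_{k-2} + \dotsb$ to be odd, with $k$
as small as possible. If $k \geq 1$, then $[D_0, y_k] = 0$, so that $y_k = z_k + [D_0,
r]$ with $z$ as above and $r \in R^{k-1}$. But then $y - z - \delta r$ is another
solution with smaller top degree. Hence $k \leq -1$. The component of degree zero of
$1 = \delta y$ now says that $1$ is a coboundary for $[D_0, -]$, which is impossible
because $H^0(R) \neq 0$. This contradicts Step~3.
\end{proof}

\newpar

It remains to produce the functions $a$ and $b$. Fix $g \colon Y \to A$. Let $P$ be the
normalized Poincar\'e bundle on $A \times \Ah$, and put $L_{\alpha} = g^* P_{\alpha}$
for $\alpha \in \Ah$. The following lemma is due to Kawatani and Okawa \cite{KO}; see
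also \cite{Pir}. We include the short proof.

\begin{lemma} \label{lem:KO}
One has $\cA \otimes L_{\alpha} \subseteq \cA$ for every $\alpha \in \Ah$.
\end{lemma}

\begin{proof}
The categories $\cA$ and $\cA^{\perp}$ have classical generators $G_1$ and $G_2$,
obtained by projecting a generator of $\Db(Y)$. By semicontinuity, the set $U$ of those
$\alpha$ for which $\mathbf{R}\!\Hom(G_1 \otimes L_{\alpha}, G_2) = 0$ is open, and it
contains the origin. Since $\cA = {}^{\perp}(\cA^{\perp})$, the assertion holds for
$\alpha \in U$. It then holds in general because $U + U = \Ah$.
\end{proof}

\newpar

Consequently, $\Ah$ acts on $\Db(X)$. The next lemma says that it acts by automorphisms
and line bundles. This is a version of Rouquier's theorem \cite{Rou}, and the resulting
formula is analogous to the one used for equivalences in \cite{PS11}.

\begin{lemma} \label{lem:action}
There are an action $\sigma \colon X \times \Ah \to X$ and a line bundle $\sN$ on $X
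\times \Ah$, trivial on $X \times \{0\}$, such that
\begin{equation} \label{eq:action}
	(\sigma \times \id_Y)^* \sE \otimes \sN \simeq \sE \otimes (g \times \id)^* P
\end{equation}
in $\Db(X \times \Ah \times Y)$.
\end{lemma}

\begin{proof}
For a smooth projective variety $T$, the kernel $\sE$ defines a functor $\Phi_T \colon
\Db(T \times X) \to \Db(T \times Y)$, which is again fully faithful \cite[\S7.1]{Huy}.
Both $\Phi_T$ and its right adjoint $\Psi_T$ commute with restriction to points of $T$.

Take $T = X \times \Ah$, and let $\sG$ be the right-hand side of \eqref{eq:action}. Its
fiber over $(x, \alpha) \in T$ is $\Phi(\sO_x) \otimes L_{\alpha}$, which belongs to
$\cA$ by Lemma~\ref{lem:KO}. Put $\sT = \Psi_T(\sG)$. The cone of $\Phi_T(\sT) \to \sG$
is annihilated by $\Psi_T$, so its fibers lie in $\cA^{\perp}$. They also lie in $\cA$,
and hence vanish. Thus $\Phi_T(\sT) \simeq \sG$, and in particular
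\begin{equation} \label{eq:fibers}
	\Phi \bigl( \sT_{(x, \alpha)} \bigr) \simeq \Phi(\sO_x) \otimes L_{\alpha}.
\end{equation}
The restriction of $\sT$ to $\alpha = 0$ is the structure sheaf of the diagonal in $X
\times X$, because $\Phi_X$ takes both objects to $\sE$.

If a fiber of $\sT$ is a sheaf, then $\sT$ is a sheaf, flat over $T$, in a neighborhood
of that fiber \cite[proof of Lemma~4.3]{Bri}. Being the skyscraper sheaf of a point is
therefore an open condition on $T$. Let $H$ be the set of those $\alpha \in \Ah$ such
that $\sT_{(x, \alpha)}$ is a skyscraper sheaf of length one for every $x \in X$. Since
$X$ is proper, $H$ contains a neighborhood of the origin. By \eqref{eq:fibers} and full
faithfulness, $H$ is closed under addition. It follows that $H = \Ah$.

Thus $\sT$ is a flat family of sheaves of length one, that is, a line bundle $\sN$ on
the graph of a morphism $\sigma \colon T \to X$. The isomorphism $\Phi_T(\sT) \simeq \sG$
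becomes \eqref{eq:action}, and \eqref{eq:fibers} shows that $\sigma$ is an action.
\end{proof}

\newpar

Let $\Bh \subseteq \Ah$ be the identity component of the kernel of the action. Let $\pi
\colon A \to B$ be the surjection dual to this inclusion, put $g_0 = \pi \circ g$, and
let $P_B$ be the normalized Poincar\'e bundle on $B \times \Bh$.

\begin{lemma} \label{lem:f0}
There is a morphism $f_0 \colon X \to B$ with the following properties.
\begin{enumerate}
\item $\sE \otimes (f_0 \times \id)^* P_B \simeq \sE \otimes (g_0 \times \id)^* P_B$ in
$\Db(X \times Y \times \Bh)$.
\item On the support of $\Phi(\sO_x)$, the morphism $g_0$ is constant with value $f_0(x)$.
\item $f_0$ is constant on the orbits of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The restriction of \eqref{eq:action} to $\Bh$ reads $\sE \otimes \sN \simeq \sE \otimes
(g_0 \times \id)^* P_B$. Given $x \in X$, choose a point $y$ in the nonempty set $\Supp
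\Phi(\sO_x)$, and restrict further to $\{(x, y)\} \times \Bh$. A nonzero cohomology sheaf
of the result gives
\[
	\bigl( \sN|_{\{x\} \times \Bh} \bigr)^{\oplus r}
		\simeq \bigl( P_B|_{\{g_0(y)\} \times \Bh} \bigr)^{\oplus r}
\]
for some $r \geq 1$. By the Krull--Schmidt theorem, the two line bundles are isomorphic.
The universal property of $P_B$ now provides a morphism $f_0$ with $\sN|_{X \times \Bh}
\simeq (f_0 \times \id)^* P_B$, and it satisfies (1) and (2). By \eqref{eq:fibers}, the
support of $\Phi(\sO_x)$ depends only on the orbit of $x$, and so (3) follows from (2).
\end{proof}

\newpar

We can now apply Proposition~\ref{prop:local} to the one-forms that come from $B$.

\begin{lemma} \label{lem:zeros}
Let $\beta \in H^0(B, \Omega_B^1)$. If $f_0^* \beta$ vanishes at a point $x \in X$, then
$g_0^* \beta$ vanishes at some point in the support of $\Phi(\sO_x)$.
\end{lemma}

\begin{proof}
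Put $M = X \times Y$, and let $i, j \colon M \to M \times B$ be the graphs of the
morphisms $(x, y) \mapsto f_0(x)$ and $(x, y) \mapsto g_0(y)$. Mukai's equivalence
\cite{Muk}, taken relative to $M$, sends $i_* \sE$ and $j_* \sE$ to the two sides of
Lemma~\ref{lem:f0}(1). Hence there is an isomorphism $\theta \colon i_* \sE \to j_*
\sE$.

Choose a regular function $h$ on an affine neighborhood $U$ of $f_0(x)$, such that $dh$
and $\beta$ agree at the point $f_0(x)$. Let $X' = f_0^{-1}(U)$ and $Y' = g_0^{-1}(U)$,
and let $a = h \circ f_0$ and $b = h \circ g_0$. On $X' \times Y' \times U$, the
isomorphism $\theta$ commutes with multiplication by $h$. Pushing forward to $X' \times
Y'$, we obtain an automorphism $\theta'$ of $\sE|_{X' \times Y'}$ with $\theta' \circ a =
b \circ \theta'$. Multiplication by a function commutes with every morphism, so $(b - a)
\theta' = 0$. Therefore $b - a$ acts as zero on $\sE|_{X' \times Y'}$.

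At the point $x$, the form $da$ agrees with $f_0^* \beta$. By Lemma~\ref{lem:f0}(2), the
support of $\Phi(\sO_x)$ is contained in $Y'$, and $db$ agrees with $g_0^* \beta$ at each
of its points. The assertion follows from Proposition~\ref{prop:local}.
\end{proof}

\newpar

The remaining one-forms are supplied by the abelian variety $G = \Ah / \Bh$, which acts
on $X$ with finite kernel. As in \cite{PS11}, we use the theorem of Nishi and Matsumura
\cite{Mat}: for such an action, the induced homomorphism $G \to \Alb X$ has finite
kernel. By Poincar\'e's reducibility theorem, we can therefore find a morphism $e \colon
X \to G$ and an isogeny $\varphi \colon G \to G$ with
\begin{equation} \label{eq:e}
	e(t \cdot x) = e(x) + \varphi(t) \qquad \text{for all $t \in G$ and $x \in X$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi' \colon A \to G$ be the composition of a polarization $A \to \Ah$ with the
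quotient map. Its restriction to $\ker \pi = \hat{G}$ is again a polarization, and so
$(\pi, \pi') \colon A \to B \times G$ is an isogeny. Choose an isogeny $\lambda$ in the
opposite direction such that $(\pi, \pi') \circ \lambda$ is multiplication by an integer
$m \geq 1$, and define
\[
	f = \lambda \circ (f_0, e) \colon X \to A.
\]
Every one-form on $A$ can be written uniquely as $\omega = \pi^* \beta + \pi'^* \gamma$,
where $\beta$ and $\gamma$ are one-forms on $B$ and $G$. Then
\[
	f^* \omega = m \bigl( f_0^* \beta + e^* \gamma \bigr).
\]
By Lemma~\ref{lem:f0}(3) and \eqref{eq:e}, the pullback of $f^* \omega$ along any orbit
map $G \to X$ is $m \varphi^* \gamma$. If $\gamma \neq 0$, it follows that $f^* \omega$
has no zeros. So if $f^* \omega$ does have a zero, then $\gamma = 0$ and $f_0^* \beta$
has a zero. Lemma~\ref{lem:zeros} then shows that $g^* \omega = g_0^* \beta$ has a zero,
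which proves the first assertion.

Now suppose that $\Phi$ is an equivalence and that $g^*$ is injective on one-forms. By
Hodge symmetry, the latter condition means that $\alpha \mapsto L_{\alpha}$ has finite
kernel. For $\alpha \in \Bh$ and $F \in \Db(X)$, Lemma~\ref{lem:f0}(1) gives
\[
	\Phi \bigl( F \otimes f_0^* P_{B, \alpha} \bigr) \simeq \Phi(F) \otimes L_{\alpha}.
\]
Taking $F = \Phi^{-1}(\sO_Y)$, we see that $L_{\alpha}$ is trivial whenever $f_0^*
P_{B, \alpha}$ is. Hence $f_0^* \colon \Bh \to \Pic^0(X)$ has finite kernel, and $f_0^*$
is injective on one-forms. If $f^* \omega = 0$, then $\gamma = 0$ as before, and
therefore $\beta = 0$.
\end{proof}

\newpar \label{par:K}

In Proposition~\ref{prop:local}, a zero was detected by the fact that the element $1$ is
not a coboundary. The same mechanism proves Theorem~\ref{thm:K}, with a Koszul complex in
place of the algebra $R$. The technique of twisting that complex by the inverse of the
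canonical bundle, and then mapping it to the complex of a dominating variety, is taken
from \cite{PS14}, where it is in turn based on the work of Viehweg and Zuo.

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Let $n = \dim X$, and fix a one-form $\omega$. For a line bundle $L$ on one of the
varieties $M = X, Y, W$, consider the complex
\[
	C(M, L) = \bigl[ L \to \Omega_M^1 \otimes L \to \dotsb \to \Omega_M^n \otimes L \bigr]
\]
in degrees $0, \dotsc, n$, whose differential is wedge product with $\omega$. When $L$
is the inverse of the canonical bundle $K_M$, the last term is $\sO_M$, and its section
$1$ defines a class $u_M \in \mathbb{H}^n \bigl( C(M, K_M^{-1}) \bigr)$. If $\omega$ has
no zeros, the complex is exact and $u_M = 0$. If $\omega$ vanishes at $x$, evaluation at
$x$ is a morphism of complexes to $\sO_x[-n]$ that sends $u_M$ to $1$. Thus $u_M \neq 0$
if and only if $\omega$ has a zero on $M$.

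Let $J_p \in H^0(W, K_W \otimes p^* K_X^{-1})$ and $J_q \in H^0(W, K_W \otimes q^*
K_Y^{-1})$ be the Jacobians of $p$ and $q$. They represent the classes $p^* u_X$ and $q^*
u_Y$. The hypothesis $K_X \leq K_Y$ says that $J_p / J_q$ is a regular morphism $q^*
K_Y^{-1} \to p^* K_X^{-1}$. It induces a morphism of complexes
\[
	C(W, q^* K_Y^{-1}) \to C(W, p^* K_X^{-1})
\]
that sends $q^* u_Y$ to $p^* u_X$. So if $\omega$ has no zeros on $Y$, then $p^* u_X =
0$.

It is now enough to see that $p^*$ is injective on hypercohomology. The hypercohomology of
$C(M, L)$ is computed by smooth $L$-valued forms with differential $\dbar + \omega
\wedge$, and equally by $L$-valued currents. Push-forward of currents along $p$ commutes
with this differential, and $p_* p^*$ is the inclusion of forms into currents because $p$
is birational. Therefore $p^*$ is injective, and $u_X = 0$.
\end{proof}

\newpar

We end by comparing Proposition~\ref{prop:local} with the method of Lieblich and Olsson.
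Their starting point is an isomorphism like $\theta$ in Lemma~\ref{lem:zeros}. When one of
the two morphisms is flat, they use the vanishing of negative Ext groups to descend the
kernel to the fiber product \cite[Theorem~1.1]{LO}. Step~2 above uses the same vanishing
for a similar purpose: it is the analogue of descending $\Phi(\sO_x)$ to the hypersurface
$b = 0$. We work with one function and one object at a time, so we need no flatness. We
also never construct a functor between the singular fibers, because the algebra
\eqref{eq:Ext} already detects the critical point.

\end{document}
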